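# The dimension of Zariski's moduli space and the modality of plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the dimension of the whole moduli space of plane curve singularities of any fixed topological type, irreducible or not. No special family has more moduli than the generic one, and the dimension is given by an explicit formula in the resolution data. This also gives a formula for the minimal Tjurina number. We deduce that the left–right modality of a plane branch is a topological invariant, and we compute it. We also give close two-sided bounds for the total contact modality of any plane curve singularity.

## 1. Introduction

Let $C=\{f=0\}\subset(\mathbb C^2,0)$ be a singular reduced germ, with Milnor number $\mu$ and Tjurina number $\tau$. Zariski's moduli space $M(C)$ is the set of analytic classes of germs with the topological type of $C$ [Z].

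For $N>\mu$, the polynomials of degree at most $N$ with this topological type at $0$ form a constructible set $\Sigma$. We have $M(C)=\Sigma/G$, where $G$ is the algebraic group of $N$-jets of contact equivalences. Let $\Sigma_j$ be the union of the orbits of dimension $j$. The *number of moduli* of $\Sigma$ is
$$\dim M(C)=\max_j\,(\dim\Sigma_j-j).$$
Equivalently, Rosenlicht's theorem writes $M(C)$ as a finite union of varieties, and $\dim M(C)$ is the largest of their dimensions.

Let $\mathcal P$ be the set of points blown up in the minimal embedded resolution of $C$; we always blow up the origin. Write $q\to p$ if $q$ is proximate to $p$. Let $m_p$ be the multiplicity of the strict transform at $p$, and let $\varepsilon_p\in\{0,1,2\}$ be the number of points to which $p$ is proximate. Then $\nu_p=m_p+\varepsilon_p$ is the multiplicity of the reduced total transform at $p$.

### Previous results

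Normal forms were found by Hefez and Hernandes [HH] for branches, and by Hernandes and Rodrigues Hernandes [HR] in general. Fortuny Ayuso and Ribón [FR1] recovered those of branches using holomorphic flows. Normal forms allow one to compute the strata of $M(C)$ one topological type at a time.

General dimension results concern the *generic component* of $M(C)$. After work of Zariski, Delorme [D] and Briançon–Granger–Maisonobe [BGM] on special types, Genzmer [G1] proved that for a branch this component has dimension
$$\sum_{p\in\mathcal P}\Big\lfloor \frac{(\nu_p-3)^2}{4}\Big\rfloor. \tag{1}$$
Another proof is in [FR2], and the minimal Tjurina number of a branch is deduced in [ABAM]. For reducible curves, Genzmer [G2] gave an algorithm for the generic dimension. For one characteristic exponent, Peraire [P] treated the strata with fixed Zariski invariant.

The generic dimension of a quotient need not be its dimension. For instance, $GL_n$ acts on square matrices by left multiplication with a dense orbit, while the other orbits are parametrized by Grassmannians. To my knowledge, $\dim M(C)$ was not known in general, even for branches.

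The modality for right equivalence is $\frac12\sum(\nu_p-2)(\nu_p-3)$ [Ga, Wal, M1]. The left–right modality of branches was known in low cases by classification: see [BG] for modality $0$ and [IJ] for modality $1$.

### New results

For $S\subset\mathcal P$, put $a_p=\#\{q\in S:p\to q\}$ and $u_p=\mathbf 1_S(p)-a_p$. Define
$$d(C)=\max_{S\subset\mathcal P}\ \sum_{p\in\mathcal P}\left(\Big\lfloor\frac{(\nu_p-3+u_p)^2}{4}\Big\rfloor-a_p\right). \tag{2}$$

**Theorem A.** *Let $C$ be any singular reduced plane curve germ.*

1. *$\dim M(C)=d(C)$, and the generic component has this dimension.*
2. *The minimal Tjurina number in the topological class of $C$ is*
$$\tau_{\min}=\mu-\tfrac12\sum_{p\in\mathcal P}(\nu_p-2)(\nu_p-3)+d(C).$$
3. *For every $k\ge0$, the locus $\{\tau\ge\tau_{\min}+k\}$ has codimension at least $k$ in $\Sigma$.*

In particular, by [G1], the whole moduli space of a branch has dimension (1). For an ordinary $m$-fold point, (2) gives $\lfloor (m-2)^2/4\rfloor$. For $y^5=x^{10}$ we have $\nu=(5,6)$. The maximum is attained when $S$ consists of the second point, so $d=5$ and $\tau_{\min}=32$.

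Modality also counts deformations that change the topological type. The *left–right modality* of a primitive parametrization $\gamma:(\mathbb C,0)\to(\mathbb C^2,0)$ is the number of moduli of the left–right orbits meeting a small neighbourhood of a high jet of $\gamma$ (see [GMP]).

**Theorem B.** *The left–right modality of a singular plane branch equals $\sum_{p\in\mathcal P}\lfloor(\nu_p-3)^2/4\rfloor$. In particular, it is a topological invariant.*

Finally, let $(C_b)$ be the semiuniversal deformation of $C$. Let $\kappa(C)$ be the largest value of $\sum_{P\in\operatorname{Sing}C_b}d(C_b,P)$ occurring in every neighbourhood of $b=0$. By Theorem A and openness of versality, $\kappa(C)$ is the contact modality when all singular points of a nearby fibre are counted together.

**Theorem C.** *Let $o$ be the number of points $p$ with $m_p$ odd and $m_p\geq3$. Then*
$$0\ \le\ \kappa(C)-\sum_{m_p\ge2}\Big\lfloor\frac{(m_p-2)^2}{4}\Big\rfloor\ \le\ \frac o2 .$$

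This determines $\kappa(C)$ when $o\le1$. I do not obtain an exact formula in general. The lower bound is attained by ordinary points, and the upper bound by $y^3=x^6$.

### Method

At a general point of any family of curves, a general vector field $X$ tangent to the curve deforms with the family. Hence the Lie derivative along $X$ kills the Kodaira–Spencer classes of the family. The main step (Theorem 4) is that this Lie derivative is always surjective onto the appropriate cohomology group. The dimension of its kernel is then an Euler characteristic.

The relevance of a general tangent vector field and its dicritical divisors was discovered by Genzmer for generic curves [G1, G2]. As in [FR1], we use the actual pull-back of the vector field, including its zeros along the exceptional divisor.

## 2. An index formula

We may take $f$ to be a polynomial. Choose an affine Zariski neighbourhood $U$ of $0$ on which $f=0$ has no other singular point. Let $\pi:Y\to U$ be the resolution. All sheaves are taken in the Zariski topology.

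Let $E_p$ and $E_p^*$ be the strict and total transforms on $Y$ of the exceptional curve of $p$. Put
$$E=\sum E_p,\qquad D=E+\widetilde C,\qquad K=\sum E_p^*,\qquad v_p=(D-E_p)\cdot E_p,$$
where $\widetilde C$ is the strict transform of $C$. Then $K$ is a canonical divisor, $E_p^*\cdot E_q^*=-\delta_{pq}$, and
$$E_p=E_p^*-\sum_{q\to p}E_q^*,\qquad (K+D)\cdot E_p^*=\nu_p-2,\qquad (K+D)\cdot E_p=v_p-2. \tag{3}$$

A *cycle* is a divisor supported on $E$. For a coherent sheaf on $Y$, $H^1$ is finite-dimensional and $H^2=0$. Since $H^1(\mathcal O_Y)=0$, we have $H^1(\mathcal O_Z)=0$ for every effective cycle $Z$.

Let $V=T_Y(-\log D)$ be the rank two bundle of vector fields tangent to $D$. We use the following standard facts [Wah; Wal, Theorem 8.1; M1; M2]. The equisingular stratum in the semiuniversal deformation of $C$ is smooth, of dimension $h^1(V)$ and of codimension
$$\tau^{es}=\mu-\tfrac12\sum(\nu_p-2)(\nu_p-3).$$
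In the jet space, $\Sigma$ has codimension $\tau^{es}+2$ and the orbit $Gf$ has codimension $\tau+2$. Thus
$$\dim\Sigma-\dim Gf=\tau(f)-\tau^{es}=h^1(V). \tag{4}$$

**Lemma 1.** $H^0(Y,V)=H^0(Y\setminus E,V)$.

*Proof.* A section over $Y\setminus E=U\setminus\{0\}$ extends to a vector field on $U$ tangent to $C$. A field tangent to a reduced curve vanishes at its singular points. It therefore lifts to the blow-up of such a point, and the lift is tangent to the reduced total transform. Every centre of $\pi$ is a singular point of the reduced total transform, so we can iterate. ∎

For a cycle $F=\sum n_pE_p^*$ with $n_p\in\mathbb Z$, and a subset $S\subset\mathcal P$, put $E_S=\sum_{p\in S}E_p$ and
$$W=W_{F,S}=T_Y(-\log(D-E_S))\otimes\mathcal O_Y(-F-E_S).$$
This is a locally free sheaf of rational vector fields, equal to $V$ away from $E$. Define
$$\iota(F,S)=\sum_p\big((n_p+u_p)(\nu_p-3-n_p)-a_p\big).$$
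Maximizing over each integer $n_p$ separately gives
$$d(C)=\max_{F,S}\iota(F,S). \tag{5}$$

**Lemma 2.** *For all $F$ and $S$, we have $H^0(W)\subset H^0(V)$ and*
$$\iota(F,S)=h^1(V)-h^1(W)-\dim H^0(V)/H^0(W).$$
*In particular, $h^1(V)\ge d(C)$.*

*Proof.* The inclusion follows from Lemma 1. Choose an effective cycle $Z$ with $V_0=V(-Z)\subset W$. The long exact cohomology sequences show that the right-hand side equals $\chi(W/V_0)-\chi(V/V_0)$.

Since $\det V=\mathcal O(-K-D)$, Riemann–Roch on cycles gives
$$\chi(V(-F)/V_0)-\chi(V/V_0)=F\cdot(F+K)+(K+D)\cdot F=\sum n_p(\nu_p-3-n_p).$$
Restricting vector fields to the curves $E_p$ gives an exact sequence
$$0\to W\to V(-F)\to\bigoplus_{p\in S}T_{E_p}(-\log(D-E_p))\otimes\mathcal O(-F)\to0.$$
At a crossing $zw=0$ of $D$, exactness is seen in the basis $z\partial_z,w\partial_w$ of $V$. Since $E_S=\sum u_pE_p^*$, the last sheaf has Euler characteristic
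$$\sum_{p\in S}(3-v_p-F\cdot E_p)=|S|-(K+D+F)\cdot E_S=\sum_p\big(a_p-u_p(\nu_p-3-n_p)\big).$$
Subtracting gives $\iota(F,S)$. ∎

### The type of a vector field

At the generic point of $E_p$, choose coordinates $z,w$ with $E_p=\{z=0\}$. The stalks $T=\langle\partial_z,\partial_w\rangle$ and $V=\langle z\partial_z,\partial_w\rangle$ give a chain
$$V\supset zT\supset zV\supset z^2T\supset\cdots. \tag{6}$$

Let $0\ne X\in H^0(V)$. The smallest member of (6) containing $X$ is of one of two kinds.

- It is $z^cV$. Then $z^{-c}X$ restricts to a nonzero vector field on $E_p$.
- It is $z^{c+1}T$. Then $z^{-c-1}X$ is generically transverse to $E_p$, that is, $E_p$ is dicritical.

Let $F$ be the cycle whose coefficient along each $E_p$ is this integer $c\geq0$, and let $S$ be the set of points of the second kind. We call $(F,S)$ the *type* of $X$.

The sheaf $W=W_{F,S}$ consists of the sections of $V$ lying in the chosen member of (6) for every $p$. In particular, $X\in H^0(W)$. A section of $V$ preserves the ideal $(z)$, so bracketing with it preserves every member of (6). Hence $[V,W]\subset W$, and we obtain a $\mathbb C$-linear map of sheaves
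$$L_X:V\to W,\qquad \xi\mapsto[X,\xi].$$

## 3. Surjectivity of the Lie derivative

In this section $X$ is any nonzero section of $V$, its type is $(F,S)$, and $W=W_{F,S}$.

**Lemma 3.** *If the effective cycle $Z$ has no component in $E_S$, then $H^1(W|_Z)=0$.*

*Proof.* Put $D'=D-E_S$ and $L=-F-E_S$. For $p\notin S$ there is an exact sequence
$$0\to\mathcal O_{E_p}(L)\to W|_{E_p}\to M_p\to0,\qquad M_p=T_{E_p}(-\log(D'-E_p))\otimes\mathcal O(L).$$
By the definition of the type, $X$ has nonzero image in $M_p$. Hence
$$k_p:=\deg M_p=(L-K-D')\cdot E_p\ge0.$$

Suppose that $Z$ is a minimal counterexample. Serre duality gives a nonzero homomorphism $\phi:W\to\omega_Z=\mathcal O_Z(K+Z)$. Since $H^0(\omega_Z)=H^1(\mathcal O_Z)^*=0$, we have $\phi(X)=0$.

Let $E_p$ be a component of $Z$. The kernel of $\omega_Z\to\omega_Z|_{E_p}$ is $\omega_{Z-E_p}$. By minimality, $\phi$ does not factor through this kernel, so $\phi|_{E_p}\ne0$. Now $X$ and $\mathcal O_{E_p}(L)$ span $W|_{E_p}$ generically. Therefore $\phi$ induces a nonzero map $\mathcal O_{E_p}(L)\to\mathcal O_{E_p}(K+Z)$. Comparing degrees gives
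$$(Z-D')\cdot E_p\ge k_p.$$

Write $Z=A+Z'$ with $A=Z_{\rm red}$. For each component $E_p$ of $A$,
$$Z'\cdot E_p\ge(D'-A)\cdot E_p+k_p,$$
and both terms on the right are nonnegative. Thus $Z'^2\ge0$, and negative definiteness gives $Z'=0$. It follows that $A$ is disjoint from $D'-A$, and that $k_p=0$ for all $E_p\subset A$.

The image of $X$ in each of these $M_p$ therefore vanishes nowhere. Divide $X$ by a local equation of $F+E_S$. The resulting foliation leaves $A$ invariant, and its only singular points on $A$ are the nodes of $A$. At a node $zw=0$ it is generated by $\alpha z\partial_z+\beta w\partial_w$, where $\alpha,\beta$ are units. So the two Camacho–Sad indices at $E_p\cap E_q$ satisfy $c_{pq}c_{qp}=1$. The index theorem [CS] gives
$$E_p^2=\sum_q c_{pq},$$
summed over the neighbours of $E_p$ in $A$.

We conclude as in the usual proof of the separatrix theorem (cf. [T]). The dual graph of $A$ is a forest, so there are $t_p\in\mathbb C^*$ with $c_{pq}=-t_q/t_p$. Then $(\sum t_qE_q)\cdot E_p=0$ for all $E_p\subset A$. This contradicts the nondegeneracy of the intersection form. ∎

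**Theorem 4.** *The map $L_X:H^1(Y,V)\to H^1(Y,W)$ is surjective.*

*Proof.* Choose an effective cycle $Z$ with $-Z$ so ample that $H^1(W(-Z))=0$. Then $H^1(W)=H^1(W|_Z)$.

The identity $[X,h\xi]=X(h)\xi+h[X,\xi]$, applied at the generic points of $E$, shows that $L_X$ maps $V(-Z-E)$ into $W(-Z)$. We thus have a map of sheaves of vector spaces on $E$,
$$V|_{Z+E}\oplus\mathcal O_Z\to W|_Z,\qquad(\xi,h)\mapsto[X,\xi]+hX.$$
Let $Q$ be its cokernel.

Since $E$ is a Noetherian space of dimension one, $H^1(E,-)$ is right exact on all abelian sheaves. Moreover $H^1(\mathcal O_Z)=0$, and $H^1(V)$ surjects onto $H^1(V|_{Z+E})$. It therefore suffices to prove that $H^1(Q)=0$.

We claim that $Q$ vanishes at the generic point of $E_p$ for $p\in S$. There $W=z^{c+1}T$ and $X=z^{c+1}X'$, where $X'(z)$ is a unit. So $W$ has basis $X,\ z^{c+1}\partial_w$. For $j\ge1$ and any $h$ in the local ring,
$$[X,hz^j\partial_w]\equiv j\,h\,X'(z)\,z^{c+j}\partial_w\pmod{z^jW}.$$
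These elements and the multiples of $z^{j-1}X$ give all of $z^{j-1}W/z^jW$. Induction on $j$ proves the claim.

Let $Z_0$ be obtained from $Z$ by deleting the components in $E_S$. Let $Q'\subset Q$ be the image of $\ker(W|_Z\to W|_{Z_0})$. By the claim, $Q'$ vanishes at every generic point of $E$. Its local sections thus have finite support, so it is flasque and $H^1(Q')=0$. The sheaf $Q/Q'$ is a quotient of $W|_{Z_0}$, so $H^1(Q/Q')=0$ by Lemma 3. Hence $H^1(Q)=0$. ∎

## 4. Proof of Theorem A

**Proposition 5.** *Let $B\subset\Sigma$ be an irreducible locally closed subvariety. Then $\dim B\le\dim Gf+d(C)$ for general $f\in B$.*

*Proof.* **Step 1: a family of vector fields.** Consider the generic curve of the family over an algebraic closure $\mathbb K$ of $\mathbb C(B)$. Lemmas 1 and 2 are algebraic and hold over $\mathbb K$.

For each $p$, take the smallest member of (6) containing all of $H^0(V_{\mathbb K})$. The sections lying in the next member form a proper linear subspace. Choose $X_{\mathbb K}$ outside these finitely many subspaces, and let $(F,S)$ be its type. Then $H^0(W_{\mathbb K})=H^0(V_{\mathbb K})$, and Lemma 2 gives
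$$h^1(V_{\mathbb K})-h^1(W_{\mathbb K})=\iota(F,S).$$

These data are defined over a finite extension of $\mathbb C(B)$. Replace $B$ by a suitable smooth affine variety, étale over an open subset of $B$. The data then spread out to a simultaneous resolution $(\mathcal Y,\mathcal D)\to B$, bundles $\mathcal W\subset\mathcal V$ of vertical vector fields, and a section $\mathcal X$ of $\mathcal W$.

The $\mathcal O(B)$-modules $H^1(\mathcal V)$ and $H^1(\mathcal W)$ are finite. They commute with base change because they are top cohomology groups. After shrinking $B$, every $X_b$ has type $(F,S)$ and $h^1(V_b)-h^1(W_b)=\iota(F,S)$. Theorem 4 and (5) now give
$$\dim\ker\big(L_{X_b}:H^1(V_b)\to H^1(W_b)\big)=\iota(F,S)\le d(C). \tag{7}$$

**Step 2: the Kodaira–Spencer map lands in this kernel.** Let $\partial$ be a vector field on $B$. On an affine cover of $\mathcal Y$, choose lifts $\partial_\alpha$ of $\partial$ tangent to $\mathcal D$. The Kodaira–Spencer map $\rho:T_bB\to H^1(V_b)$ sends $\partial(b)$ to the class of $(\partial_\alpha-\partial_\beta)|_{Y_b}$.

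Each $\partial_\alpha$ preserves the ideals of the exceptional components. Bracketing with it preserves both the vertical vector fields and $\mathcal V$. Hence $[\mathcal X,\partial_\alpha]$ is a section of $\mathcal W$. The identity
$$[\mathcal X,\partial_\alpha-\partial_\beta]=[\mathcal X,\partial_\alpha]-[\mathcal X,\partial_\beta]$$
shows that $L_{X_b}\circ\rho=0$. By (7), $\operatorname{rank}\rho\le d(C)$.

**Step 3: the kernel of $\rho$ is tangent to the orbit.** Suppose $\rho(\partial(b))=0$. After correction by sections of $V_b$, the lifts glue along $Y_b$ to a section $\theta$ of $T_{\mathcal Y}(-\log\mathcal D)|_{Y_b}$. The regular functions $\theta(x)$ and $\theta(y)$ vanish on $E$. They therefore descend to elements of the maximal ideal $\mathfrak m$ at the origin.

Let $\mathbf f$ be the equation of the family, and put $f=\mathbf f_b$. The function
$$\theta(\mathbf f)=(\partial\mathbf f)_b+\theta(x)f_x+\theta(y)f_y$$
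vanishes on the curve $f=0$. Thus $(\partial\mathbf f)_b\in(f)+\mathfrak m(f_x,f_y)$, and the image of this ideal in the jet space is $T_f(Gf)$. Hence $\dim\ker\rho\le\dim Gf$. Together with Step 2, this proves the proposition. ∎

We can now prove Theorem A. By (4), the sets $\Sigma_j$ are exactly the strata of constant Tjurina number. Proposition 5 gives
$$\dim\Sigma_j-j\le d(C)\quad\text{for all }j. \tag{8}$$
On the other hand, (4) and Lemma 2 give
$$\dim\Sigma-j=\tau-\tau^{es}\ge d(C)$$
on every nonempty $\Sigma_j$.

Some $\Sigma_j$ has the dimension of $\Sigma$. For this stratum both inequalities are equalities. It therefore has $d(C)$ moduli, and its Tjurina number $\tau^{es}+d(C)$ is minimal. This proves parts 1 and 2. Inequality (8) now reads $\dim\Sigma_j\le\dim\Sigma-(\tau-\tau_{\min})$, which is part 3. ∎

## 5. Proof of Theorem B

For a branch, $d(C)$ equals (1), by Theorem A and [G1]. We must show that this number cannot increase under a small deformation of the parametrization. We do so by expressing it as a maximum over ideals.

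Let $I\subset\mathcal O=\mathbb C\{x,y\}$ be an $\mathfrak m$-primary ideal. On a log resolution, write $I\mathcal O_{Y'}=\mathcal O_{Y'}(-\sum n_pE_p^*)$. We use the following classical facts [Ca, Chapters 4 and 8].

- The $n_p$ satisfy the proximity inequalities $n_p\ge\sum_{q\to p}n_q$. Every nonzero finite system satisfying them comes from an integrally closed ideal.
- The colength satisfies $\ell(I)\ge\sum n_p(n_p+1)/2$, with equality if $I$ is integrally closed.
- A general $h\in I$ is reduced and has multiplicities $n_p$. Its number of branches is $r=\sum_p(n_p-\sum_{q\to p}n_q)=\sum(1-\varepsilon_p)n_p$, and its delta invariant is $\delta=\sum n_p(n_p-1)/2$.
- With intersection numbers taken at the origin,
$$\operatorname{ord}_CI:=\min_{h\in I}(h\cdot C)=\sum n_pm_p,\qquad e(I):=\min_{h,h'\in I}(h\cdot h')=\sum n_p^2.$$

Let $g(I)$ be the least genus of the Milnor fibre of a reduced element of $I$. The Milnor fibre of a nearby germ embeds in that of the central germ, so this genus is upper semicontinuous in the germ. The minimum is therefore attained by a general element, and $g(I)=\delta-r+1$. Put
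$$\psi(C,I)=\operatorname{ord}_CI-3\ell(I)+g(I)-1.$$
The facts above give
$$\psi(C,I)\le\sum_p n_p(m_p+\varepsilon_p-3-n_p), \tag{9}$$
with equality if $I$ is integrally closed.

**Lemma 6.** *Let $C$ be a singular branch. Then $\psi(C,I)\le d(C)$ for every $I$. If $d(C)>0$, equality holds for an ideal whose colength depends only on the topological type of $C$.*

*Proof.* For $p\notin\mathcal P$ we have $m_p+\varepsilon_p\le2$, so the corresponding term of (9) is nonpositive. For $p\in\mathcal P$ the term is at most $\lfloor(\nu_p-3)^2/4\rfloor$. This proves the inequality.

For equality, we need integers $(n_p)_{p\in\mathcal P}$ satisfying the proximity inequalities, such that
$$\eta_p:=2n_p-\nu_p+3\in\{-1,0,1\}.$$
By (3),
$$2\Big(n_p-\sum_{q\to p}n_q\Big)=s_p-3+\eta_p,\qquad\text{where } s_p=v_p+\sum_{q\to p}(1-\eta_q). \tag{10}$$
Order the points as $p_0,p_1,\dots$, and choose the $\eta_p$ starting from the last point. At each step, (3) gives $s_p\equiv\nu_p \pmod 2$. Take $\eta_p=0$ if $s_p$ is odd, $\eta_p=1$ if $s_p=2$, and $\eta_p=-1$ otherwise. Since $s_p\ge v_p\ge1$, the quantity (10) is nonnegative unless $s_p=1$. It remains to exclude this case.

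If $p^+$ is the next point on the branch, then $v_p=\varepsilon_p+2-\varepsilon_{p^+}$. Call $p$ *good* if $\eta_p\le0$. This holds whenever $s_p\ge3$. In particular, it holds if $v_p=3$, or if $v_p=2$ and some good point is proximate to $p$.

A satellite point has $v_p=3$, or has $v_p=2$ and is followed by a satellite. By descending induction, all satellite points are good. Let $p_j$ be the first satellite. It is proximate to $p_{j-2}$, so the points $p_{j-2},\dots,p_1$ are successively good. (This list is empty if $j=2$.)

A point with $v_p=1$ is either the origin or a free point followed by a satellite. In both cases we have just found a good point proximate to it. Hence $s_p\ge2$ for all $p$.

If $d(C)>0$, the resulting system $(n_p)$ is nonzero. Its integrally closed ideal has the required properties. ∎

Now let $\gamma$ parametrize $C$, and identify high jets of parametrizations with polynomials. Near $\gamma$ the delta invariant is bounded. So only finitely many topological types occur, and one jet order determines all the nearby parametrizations [GMP].

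*Lower bound.* The jets with the topological type of $C$ form an irreducible set, namely the saturation of its Puiseux parametrizations under a connected group. Every neighbourhood of $\gamma$ is thus Zariski dense in this set. The modality is therefore at least the generic dimension $d(C)$.

*Upper bound.* Smooth branches form a single orbit. For a fixed singular type $C'$, relating a parametrization to the jets of its equations is a constructible correspondence. It induces a bijection between left–right orbits and contact orbits. The parametrizations of type $C'$ therefore have $d(C')$ moduli, by Theorem A. It remains to show that $d(C')\le d(C)$ whenever $\gamma$ is a limit of parametrizations $\gamma_i$ of type $C'$.

We may assume $d(C')>0$. Let $C_i$ be the image of $\gamma_i$. Lemma 6 gives ideals $I_i$ of a fixed colength with $\psi(C_i,I_i)=d(C')$. The punctual Hilbert scheme is compact, so a subsequence converges to an ideal $I$ of the same colength.

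Every element of $I$ is a limit of elements of $I_i$. For large $i$ we thus have $\operatorname{ord}_{C_i}I_i\le\operatorname{ord}_CI$ and $g(I_i)\le g(I)$. Therefore
$$d(C')=\psi(C_i,I_i)\le\psi(C,I)\le d(C).\qquad∎$$

## 6. Proof of Theorem C

The Scott deformation of $C$ has nearby fibres with an ordinary $m_p$-fold point for each $p$ with $m_p\ge2$ [JS, §1]. This gives the lower bound.

For the upper bound, let $\mathcal P'=\{p:m_p\ge2\}$. Put $\varphi(m)=\lfloor(m-2)^2/4\rfloor$ for even $m$, and $\varphi(m)=\lfloor(m-2)^2/4\rfloor+\frac12$ for odd $m$. Let $\Phi(C)=\sum_{p\in\mathcal P'}\varphi(m_p)$. The required inequality $\kappa(C)\le\Phi(C)$ follows from the next two lemmas.

**Lemma 7.** $d(C)\le\Phi(C)$.

*Proof.* Fix $S$, and put $x_p=\varepsilon_p-1+u_p\in\{-1,0,1,2\}$. The term of (2) at $p$ is $\lfloor(m_p-2+x_p)^2/4\rfloor-a_p$. If $x_p=-1$, then $p\notin S$ and $a_p=\varepsilon_p$. In particular, the terms with $m_p=1$ are nonpositive, and we discard them.

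For $p\in\mathcal P'$, write the term as $\varphi(m_p)+\frac12x_pm_p+c_p$. Expanding the square gives
$$c_p=1-\varepsilon_p\ \text{ if }x_p=-1,\qquad c_p\le0\ \text{ if }x_p=0,\qquad c_p\le-1\ \text{ if }x_p\ge1.$$
Moreover,
$$\sum_{p\in\mathcal P'}x_pm_p=-\sum_{p\in\mathcal P'\setminus S}r_p,\qquad\text{where } r_p=m_p-\sum_{q\in\mathcal P',\,q\to p}m_q\ge0.$$
So the only possible positive contribution beyond $\Phi(C)$ is $c_p=1$ at the origin, and it occurs only if the origin is not in $S$.

In that case, take a maximal point $p$ of $\mathcal P'\setminus S$. If no point of $\mathcal P'$ is proximate to $p$, then $r_p/2\ge1$. Otherwise such a point $q$ lies in $S$, so $x_q\ge1$ and $c_q\le-1$. Either way, the positive contribution is cancelled. ∎

**Lemma 8.** *For $b$ near $0$, $\ \sum_{P\in\operatorname{Sing}C_b}\Phi(C_b,P)\le\Phi(C)$.*

*Proof.* For $\beta\in\{1,3\}$, put $\Psi_\beta(C)=\sum_{m_p>\beta}\lfloor(m_p-\beta)^2/4\rfloor$. Then $\Phi=(\Psi_1+\Psi_3)/2$, so it suffices to treat each $\Psi_\beta$. We have
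$$\Psi_\beta(C)=\max_I\big(\operatorname{ord}_CI-2\beta\,\ell(I)+(\beta-1)e(I)\big), \tag{11}$$
where $I$ ranges over ideals of finite colength, including $\mathcal O$. Indeed, by the facts in §5, the expression is at most $\sum n_p(m_p-\beta-n_p)$. The value $\Psi_\beta(C)$ is attained by the integrally closed ideal with $n_p=\max(0,\lfloor(m_p-\beta)/2\rfloor)$. These numbers satisfy the proximity inequalities because the $m_p$ do.

Let $b_i\to0$. Choose a maximizing ideal at each singular point of $C_{b_i}$, as above. Together these define finite subschemes of $\mathbb C^2$ of bounded length, whose supports tend to $0$. By properness of the Hilbert–Chow morphism, a subsequence of constant length converges to a subscheme of the same length supported at $0$. Let $I$ be its ideal.

Elements of $I$ extend to the nearby ideals. By conservation of intersection numbers, the sums of $\operatorname{ord}$ and of $e$ over the nearby points are at most $\operatorname{ord}_CI$ and $e(I)$. Formula (11) gives $\sum_P\Psi_\beta(C_{b_i},P)\le\Psi_\beta(C)$ for large $i$ in the subsequence. Since the sequence was arbitrary, the lemma follows. ∎

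## References

- [ABAM] M. Alberich-Carramiñana, P. Almirón, G. Blanco, A. Melle-Hernández, *The minimal Tjurina number of irreducible germs of plane curve singularities*, Indiana Univ. Math. J. 70 (2021).
- [BG] J. W. Bruce, T. Gaffney, *Simple singularities of mappings $\mathbb C,0\to\mathbb C^2,0$*, J. London Math. Soc. 26 (1982).
- [BGM] J. Briançon, M. Granger, Ph. Maisonobe, *Le nombre de modules du germe de courbe plane $x^a+y^b=0$*, Math. Ann. 279 (1988).
- [Ca] E. Casas-Alvero, *Singularities of Plane Curves*, Cambridge Univ. Press, 2000.
- [CS] C. Camacho, P. Sad, *Invariant varieties through singularities of holomorphic vector fields*, Ann. of Math. 115 (1982).
- [D] C. Delorme, *Sur les modules des singularités des courbes planes*, Bull. Soc. Math. France 106 (1978).
- [FR1] P. Fortuny Ayuso, J. Ribón, *Analytic moduli of plane branches and holomorphic flows*, arXiv preprint, 2017.
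- [FR2] P. Fortuny Ayuso, J. Ribón, *Construction of a basis of Kähler differentials for generic plane branches*, arXiv:2405.09684.
- [Ga] A. M. Gabrielov, *Bifurcations, Dynkin diagrams, and modality of isolated singularities*, Funct. Anal. Appl. 8 (1974).
- [G1] Y. Genzmer, *Dimension of the moduli space of a germ of curve in $\mathbb C^2$*, Int. Math. Res. Not. (2022); arXiv:1610.05998.
- [G2] Y. Genzmer, *The Saito vector field of a germ of complex plane curve*, arXiv:2403.06587.
- [GMP] G.-M. Greuel, K. Mehmood, G. Pfister, *Unimodal singularities of parametrized space curves*, arXiv:2611.13377.
- [HH] A. Hefez, M. E. Hernandes, *The analytic classification of plane branches*, Bull. London Math. Soc. 43 (2011).
- [HR] M. E. Hernandes, M. E. Rodrigues Hernandes, *The analytic classification of plane curves*, arXiv:2010.04874.
- [IJ] G. Ishikawa, S. Janeczko, *The complex symplectic moduli spaces of uni-modal parametric plane curve singularities*, IM PAN Preprint 664 (2006).
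- [JS] T. de Jong, D. van Straten, *Deformation theory of sandwiched singularities*, Duke Math. J. 95 (1998).
- [M1] J.-F. Mattei, *Modules de feuilletages holomorphes singuliers I: équisingularité*, Invent. Math. 103 (1991).
- [M2] J.-F. Mattei, *Quasi-homogénéité et équiréductibilité de feuilletages holomorphes en dimension deux*, Astérisque 261 (2000).
- [P] R. Peraire, *Moduli of plane curve singularities with a single characteristic exponent*, Proc. Amer. Math. Soc. 126 (1998).
- [T] M. Toma, *A short proof of a theorem of Camacho and Sad*, Enseign. Math. 45 (1999).
- [Wah] J. Wahl, *Equisingular deformations of plane algebroid curves*, Trans. Amer. Math. Soc. 193 (1974).
- [Wal] C. T. C. Wall, *Notes on the classification of singularities*, Proc. London Math. Soc. 48 (1984).
- [Z] O. Zariski, *Le problème des modules pour les branches planes*, with an appendix by B. Teissier, Hermann, 1986.
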